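\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\ms}{\mathsf}
\newcommand{\mk}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\RR}{\mathbf R}
\newcommand{\UX}{\ms UX}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hg}{{}_2F_1}

\title{Curvature along the Fuchsian locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
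We compute the Levi-Civita connection and the full curvature tensor of the pressure metric on the Hitchin component of $\ms{PSL}(n,\mathbb R)$, for every $n$, at every Fuchsian point. The formulas involve holomorphic differentials, their Rankin--Cohen brackets and the spectrum of the surface. They show that the Fuchsian locus is totally geodesic, and Hitchin's coordinates are geodesic, only for $n\leq3$. For $n\geq 6$, every complex line tangent to the Fuchsian locus is positively curved. For $n\geq3$, the sectional curvature is bounded neither above nor below, and the metric is not K\"ahler for any complex structure.

\medskip
\noindent{\sc R\'esum\'e}. Nous calculons, pour tout $n$, la connexion de Levi-Civita et le tenseur de courbure de la m\'etrique de pression aux points fuchsiens de la composante de Hitchin de $\ms{PSL}(n,\mathbb R)$. Le lieu fuchsien n'est totalement g\'eod\'esique que pour $n\leq3$, et ses droites complexes tangentes sont de courbure positive pour $n\geq6$. Pour $n\geq3$, la courbure n'est ni major\'ee ni minor\'ee, et la m\'etrique n'est pas k\"ahl\'erienne.
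\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

The local geometry of the Weil--Petersson metric rests on two classical computations. Ahlfors \cite{Ahl} showed that its first derivatives vanish at the origin of Bers coordinates. Tromba \cite{Tro} and Wolpert \cite{Wol} expressed its curvature through the resolvent of the Laplacian and deduced that it is negative. In this paper we carry out both computations for the pressure metric of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS}, at the Fuchsian points of the Hitchin component.

Fix a closed hyperbolic surface $X$ with underlying oriented surface $\Sigma$, and let $\mc H(\Sigma,n)$ be the Hitchin component of representations $\pi_1(\Sigma)\to\ms{PSL}(n,\mathbb R)$. It contains a copy of Teichm\"uller space, the \emph{Fuchsian locus}. Hitchin \cite{Hit} gave global coordinates on $\mc H(\Sigma,n)$, centered at the Fuchsian point $X$, with values in
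$$Q=Q_2\oplus\cdots\oplus Q_n\ ,\qquad Q_k=H^0(X,K^k)\ .$$
Labourie and Wentworth \cite{LW} proved that at the origin the $Q_k$ are orthogonal for the pressure metric, which is a multiple of the Petersson pairing on each of them. Sambarino \cite{Sam} extended this to the pressure forms of other length functions. Dai \cite{Dai} went one order further for $n=3$. She proved that Hitchin's coordinates are geodesic at the origin, and conjectured the same for $n\geq4$ \cite[Conjecture 1.2]{Dai}. Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM} ask whether the Fuchsian locus is totally geodesic for $n\geq4$. The study of the curvature is Problem 3 of \cite{BCS}.

Our answer has an algebraic ingredient and an analytic one. Let $\mk a$ be the space of real traceless diagonal matrices, with simple roots $\alpha_i$ and coroots $\alpha_i^\vee$. Define an operator $\mc C$ and a product $\star$ on $\mk a$ by
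\begin{equation}\label{eqn:C}
\mc Ch=\sum_{i=1}^{n-1}i(n-i)\,\alpha_i(h)\,\alpha_i^\vee\ ,\qquad \alpha_i(h\star h')=\alpha_i(h)\,\alpha_i(h')\ .
\end{equation}
The eigenvalues of $\mc C$ are $k(k-1)$, $2\leq k\leq n$, and its eigenlines are the Kostant lines of \cite{Sam}. The first is spanned by $A_0=\operatorname{diag}(\frac{n-1}2,\frac{n-3}2,\ldots,\frac{1-n}2)$. Call $\varphi\in\mk a^*$ \emph{admissible} if $\varphi(A_0)=1$ and $\varphi$ vanishes on none of these lines. Applying $\varphi$ to the ordered logarithms of the moduli of the eigenvalues gives a length function, and hence a pressure form $\PP$. The pressure metric of \cite{BCLS} corresponds to $\varphi(h)=\frac2{n-1}h_{11}$, and the Liouville pressure metric of \cite{BCLS2} to $\varphi=\alpha_1$. Both are admissible. We fix an admissible $\varphi$, let $h_k$ be the $k(k-1)$-eigenvector with $\varphi(h_k)=1$, and introduce the rational functions
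\begin{equation}\label{eqn:rho}
\rho_{ab}(\lambda)=\varphi\left((\lambda+\mc C)^{-1}\,\mc C(h_a\star h_b)\right)\ .
\end{equation}
For instance, $\rho_{2b}(\lambda)=b(b-1)/(\lambda+b(b-1))$ for all $n$ and $\varphi$.

On the analytic side, we regard differentials as functions on the unit tangent bundle $\UX$. Let $\E$ be the mean for the Liouville probability measure, $\langle g,h\rangle=\E(g\bar h)$, and $g^t$ the composition of $g$ with the geodesic flow at time $t$. The \emph{covariance} is the complex bilinear form
$$\Cov(g,h)=\int_{\mathbb R}\bigl(\E(g\,h^t)-\E(g)\E(h)\bigr)\,\d t\ .$$
The functions of mean zero split into eigenspaces $\mc E_\lambda$ of the Casimir operator. Here $\lambda$ is a positive eigenvalue of the Laplacian, or $\lambda=c-c^2$ for an integer $c\geq1$. We write $g_\lambda$ for the projection of $g$ to $\mc E_\lambda$. On each $\mc E_\lambda$ the covariance is explicit (Proposition \ref{pro:cov}). For $p\in Q_a$ and $q\in Q_b$, let $[p,q]_m\in Q_{a+b+m}$ be the Rankin--Cohen bracket \eqref{eqn:RC}, so that $[p,q]_0=pq$. With $\lambda=s(1-s)$, set
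\begin{gather*}
\beta_k=\frac{2\sqrt\pi\,\Gamma(k)}{\Gamma(k+\frac12)}\ ,\qquad
T_{ab}(\lambda)=\frac{2\sqrt\pi\,\Gamma(a)\Gamma(b)}{\Gamma(\frac{a+b+s}2)\,\Gamma(\frac{a+b+1-s}2)}\ ,\\
t_{ab}^m=\frac{2^{m+1}}{m!}\cdot\frac{\Gamma(a)\Gamma(b)\,\Gamma(\frac{m+1}2)\,\Gamma(a+b+m+\frac12)}{\Gamma(a+\frac{m+1}2)\,\Gamma(b+\frac{m+1}2)\,\Gamma(a+b+\frac m2)}\ .
\end{gather*}
Let $\ms T_\lambda$ be the symmetric bilinear map on $\mc V=Q\oplus\overline Q$, commuting with conjugation, such that
\begin{align*}
\ms T_\lambda(p,\bar q)&=T_{ab}(\lambda)\,(p\bar q)_\lambda\ ,\\
\ms T_\lambda(p,q)&=\begin{cases}t^m_{ab}\,[p,q]_m&\text{if $\lambda=c-c^2$, $c=a+b+m$, $m\geq0$ even;}\\0&\text{otherwise.}\end{cases}
\end{align*}

We scale Hitchin's coordinates so that the first variation of the length of a closed geodesic in the direction $q$ is the period of $q+\bar q$ (Section \ref{sec:hol}), and we identify this tangent vector with the function $q+\bar q$. The complexified tangent space is then $\mc V$, and tensors are extended to it multilinearly. Elements of $Q_k$ or $\overline Q_k$ are said to have \emph{degree} $k$. In $\nabla_uv$, vectors are regarded as constant vector fields. The sign of the curvature tensor is such that $\RR(u,v,v,u)$ is the sectional curvature for orthonormal $u,v$. The following is proved in Section \ref{sec:main}.

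\begin{theorem}{\sc[Connection and curvature]}\label{thm:main}
Let $n\geq2$ and let $\varphi$ be admissible. At the Fuchsian point $X$, for $p\in Q_a$, $q\in Q_b$, $r\in Q_c$, the following hold.
\begin{enumerate}
\item $\PP(p,q)=0$ and $\PP(p,\bar q)=\beta_a\langle p,q\rangle$.
\item $\PP(\nabla_pq,r)=0$. If $m=c-a-b$ is even and nonnegative, then
\begin{align*}
\PP(\nabla_pq,\bar r)&=\left(\rho_{ab}(c-c^2)-\tfrac12\right)\beta_c\,t^m_{ab}\,\langle[p,q]_m,r\rangle\ ,\\
\PP(\nabla_p\bar r,q)&=\left(\rho_{ac}(b-b^2)-\tfrac12\right)\beta_c\,t^m_{ab}\,\langle[p,q]_m,r\rangle\ .
\end{align*}
For all other $m$, the two left hand sides vanish.
\item $\RR(x,y,z,w)=G(x,w;y,z)-G(x,z;y,w)$, where $G$ is multilinear and, for $x,w,y,z$ of degrees $a,b,c,d$,
\begin{multline*}
G(x,w;y,z)=-\PP(x,w)\,\PP(y,z)-\PP(\nabla_xw,\nabla_yz)\\
+\sum_\lambda\left(\rho_{ab}\,\rho_{cd}-\frac{\rho_{ab}+\rho_{cd}}2\right)(\lambda)\cdot\Cov\bigl(\ms T_\lambda(x,w),\ms T_\lambda(y,z)\bigr)\ .
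\end{multline*}
The sum is over those $\lambda$ for which both arguments of $\Cov$ are nonzero. None of them is a pole, and the series converges absolutely.
\end{enumerate}
\end{theorem}

Part (1) is the theorem of Labourie and Wentworth (see Remark \ref{rem:constant} about the constant). Parts (2) and (3) are the new statements. For $n\leq3$ one always has $c<a+b$, so (2) recovers Dai's theorem. For $n\geq4$ it disproves her conjecture and, for admissible $\varphi$, answers the question of \cite{BHMM}.

\begin{corollary}{\sc[Second fundamental form]}\label{cor:II}
The second fundamental form of the Fuchsian locus is given, for $p,q\in Q_2$, by ${\rm II}(p,\bar q)=0$ and
$${\rm II}(p,q)=-\sum_{\substack{4\leq c\leq n\\ c\ \mathrm{even}}}\frac{c^2-c+2}{2(c^2-c-2)}\,t_{22}^{c-4}\,[p,q]_{c-4}=-\frac{49}{18}\,pq-\frac{11}5\,[p,q]_2-\cdots$$
For $n\geq4$, the Fuchsian locus contains no nonconstant geodesic arc of $\PP$, and Hitchin's coordinates are not geodesic at the origin for any $X$.
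\end{corollary}

This bending is strong enough to reverse the sign of the Weil--Petersson curvature. For $q\neq0$, let $K(q)$ be the sectional curvature of $\PP$ on the real tangent plane corresponding to $\mathbb Cq$.

\begin{theorem}{\sc[Positive curvature]}\label{thm:positive}
If $n\geq6$, then $K(q)\geq1/648$ for every closed hyperbolic surface $X$ and every nonzero $q\in Q_2$. If $n\leq5$, then every $X$ of sufficiently large injectivity radius carries some $q\in Q_2$ with $K(q)<0$.
\end{theorem}

Our last result covers every $n\geq3$. It comes from the term of Theorem \ref{thm:main}(3) attached to a small eigenvalue of the Laplacian.

\begin{theorem}{\sc[Pinching a separating curve]}\label{thm:pinch}
Let $n\geq3$, and let $\Sigma$ have any genus at least two. Suppose that the admissible form $\varphi$ has positive coefficients in the basis of simple roots, as is the case for the pressure metric. Then the sectional curvatures of $\PP$ at Fuchsian points are bounded neither above nor below. Moreover, no complex structure on a neighborhood of the Fuchsian locus makes $\PP$ K\"ahler.
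\end{theorem}

Thus the pressure metric is nonpositively curved, or K\"ahler, only for $n=2$. We do not compute the curvature away from the Fuchsian locus.

The proof of Theorem \ref{thm:main} has two components. The first, in Section \ref{sec:hol}, is a formula for the second variation of eigenvalues. It continues the gauge theoretic computation of \cite{LW}; such formulas were found by Wolf \cite{Wolf} for $n=2$ and by Dai for $n=3$. The second, in Section \ref{sec:corr}, is a differential equation for correlations of holomorphic differentials, obtained from the Casimir operator as for conformal blocks \cite{DO}. The Laplace transforms of its solutions satisfy a recursion adjoint to one satisfied by the coefficients of the second variation. The resulting sum telescopes, and its boundary terms cancel the contribution of Hitchin's equation. What remains is $\rho_{ab}$. The applications are in Section \ref{sec:appl}. Theorem \ref{thm:positive} also uses the spectral identities and the positivity method of Kravchuk--Maz\'a\v c--Pal \cite{KMP} and Bonifacio \cite{Bon}.

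\tableofcontents

\section{Preliminaries}

Sections \ref{sec:holom} and \ref{sec:Lie} fix notation for two actions of $\mk{sl}(2)$, one on functions and one on matrices. Section \ref{sec:mixing} gives mixing estimates that are uniform in $X$, and Section \ref{sec:press} recalls the pressure form.

\subsection{Holomorphic differentials}\label{sec:holom}

\subsubsection{The Casimir operator}
The group $\ms{PSL}(2,\mathbb R)$ acts on $\UX$ on the right. Sections of $K^d$ are the functions of \emph{weight} $d$ for the rotation of the fibers; let $\ms w$ act on them by $d$. The generator of the geodesic flow is $Z=\eta_++\eta_-$, where
$$[\ms w,\eta_\pm]=\pm\eta_\pm\ ,\qquad[\eta_+,\eta_-]=\tfrac12\ms w\ ,\qquad\overline{\eta_+}=\eta_-=-\eta_+^*\ .$$
The space $Q_k$ is the kernel of $\eta_-$ in weight $k$. The Casimir operator is
\begin{equation}\label{eqn:casimir}
\Omega=-4\eta_\mp\eta_\pm-\ms w(\ms w\pm1)\ .
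\end{equation}
In weight zero it is the nonnegative Laplacian. For $g\in\mc E_\lambda$ of weight $d$ we get
\begin{equation}\label{eqn:ladder}
4\Vert\eta_\pm g\Vert_2^2=(\lambda+d(d\pm1))\,\Vert g\Vert_2^2\ .
\end{equation}
Hence $\Omega\geq-|d|(|d|-1)$ in weight $d$, and so
\begin{equation}\label{eqn:gap}
\Omega+k(k-1)\geq2\quad\text{in weight $d$, whenever } k\geq\max(2,|d|+1)\ .
\end{equation}
For $\lambda>0$, the space $\mc E_\lambda$ is generated under $\eta_\pm$ by eigenfunctions of the Laplacian. For $\lambda=c-c^2$, it is the closed sum of the spaces $\eta_+^jQ_c$, $j\geq0$, and their conjugates.

We shall also use the horocyclic fields $U_\pm=\eta_+-\eta_-\mp\ms w$, which satisfy
\begin{equation}\label{eqn:U}
[Z,U_\pm]=\pm U_\pm\ ,\quad[U_+,U_-]=-2Z\ ,\quad\Omega=-Z^2+\tfrac12(U_+U_-+U_-U_+)\ .
\end{equation}

\subsubsection{Rankin--Cohen brackets}
For $p\in Q_a$ and $q\in Q_b$, define $[p,q]_m$ as the orthogonal projection of $p\,\eta_+^mq$ to $Q_{a+b+m}$. Integration by parts gives $[p,q]_m=(-1)^m[q,p]_m$. By \eqref{eqn:casimir},
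\begin{equation}\label{eqn:lower}
-4\eta_-\eta_+^jq=j(2b+j-1)\,\eta_+^{j-1}q\ .
\end{equation}
Writing $(x)_j=x(x+1)\cdots(x+j-1)$, we recover the classical expression (cf.\ \cite{Zag})
\begin{equation}\label{eqn:RC}
[p,q]_m=\frac{(2a)_m(2b)_m}{(2a+2b+m-1)_m}\sum_{j=0}^m(-1)^j\binom mj\frac{\eta_+^jp\cdot\eta_+^{m-j}q}{(2a)_j(2b)_{m-j}}\ .
\end{equation}
Indeed, the right hand side is killed by $\eta_-$, and by Vandermonde's identity it equals $p\,\eta_+^mq$ modulo the image of $\eta_+$.

\subsubsection{Poincar\'e series}\label{sec:poinc}
Let $k\geq2$, let $z$ be a disk coordinate centered at a point $o$ of the universal cover, and let $\Theta_o=\sum_{\gamma}\gamma^*(\d z^k)$, summed over the deck group. The norm of $\d z^k$ at distance $R$ from $o$ is $O(e^{-kR})$, and a ball of radius $R$ contains $O(e^R)$ points of the orbit of $o$. Hence
\begin{equation}\label{eqn:tail}
\sum_{\gamma\,:\,d(\gamma x,o)\geq R}|\gamma^*(\d z^k)|(x)\leq Ce^{-R}\ ,
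\end{equation}
where $C$ depends only on $k$ and on a lower bound for the injectivity radius at $o$. By unfolding and the mean value property, $\int_Xq\,\overline\Theta_o\,\d A$ is a universal nonzero multiple of $(q/\d z^k)(o)$. This also holds for bounded $q$ on surfaces of finite area.

\subsection{Lie theory}\label{sec:Lie}
Let $n_+$ have entries $\sqrt{i(n-i)}$ in positions $(i,i+1)$ and zero elsewhere, and let $n_-=n_+^*$. Then $[A_0,n_\pm]=\pm n_\pm$ and $[n_+,n_-]=2A_0$. The matrices
$$\ms h=\tfrac12(n_++n_-)\ ,\qquad\ms e=A_0+\tfrac12(n_--n_+)\ ,\qquad\ms f=\ms e^*$$
satisfy the same relations as $A_0,n_+,n_-$ and span the same principal $\mk{sl}(2)$. Its Casimir operator on $\mk{sl}(n,\mathbb C)$ is
\begin{equation}\label{eqn:C2}
\mc C=\ad_{A_0}^2+\tfrac12(\ad_{n_+}\ad_{n_-}+\ad_{n_-}\ad_{n_+})=\ad_{\ms f}\ad_{\ms e}+\ad_{\ms h}(\ad_{\ms h}+1)\ ,
\end{equation}
which restricts to \eqref{eqn:C} on $\mk a$. We have $\mk{sl}(n,\mathbb C)=V_2\oplus\cdots\oplus V_n$, where $V_k$ is irreducible with highest weight vector $\ms e^{k-1}$, and $\mc C=k(k-1)$ on $V_k$ \cite{Kos}.

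The operator \eqref{eqn:C} is tridiagonal in the entries of $h$, with nonzero off-diagonal coefficients. So an eigenvector has $h_{11}\neq0$, and $(n-1)\alpha_1(h)=k(k-1)h_{11}\neq0$. This shows that the two examples in the introduction are admissible.

Write $Y^{(j)}$ for the component of a matrix $Y$ on which $\ad_{A_0}=j$, so that $Y^{(0)}$ is its diagonal. Let $E$ be a real multiple of $\ms e^{k-1}$. Since $n_\pm=\ms h\pm(A_0-\ms e)$, we have $[n_\pm,E]=(k-1\pm\ad_{A_0})E$. Also, conjugation by $\operatorname{diag}((-1)^i)$ exchanges $\ms e$ and $\ms f$. Therefore
\begin{equation}\label{eqn:Ej}
[n_\pm,E^{(j)}]=(k\pm j)E^{(j\pm1)}\ ,\qquad(E^{(j)})^*=(E^*)^{(-j)}=(-1)^jE^{(-j)}\ .
\end{equation}
In particular $E^{(0)}=0$ forces $E=0$. Let $E_k$ be the multiple of $\ms e^{k-1}$ with $E_k^{(0)}=h_k$, and set
$$M_j=M_j^{ab}=\bigl[E_a^{(j)},(E_b^{(j)})^*\bigr]=(-1)^j\bigl[E_a^{(j)},E_b^{(-j)}\bigr]\in\mk a\ .$$
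Taking adjoints shows that $M_j^{ab}=M_j^{ba}$. Hence $M_{-j}=-M_j$ and $M_0=0$.

\begin{lemma}\label{lem:M}
The $M_j$ lie in the span $\mk a_{ab}$ of the $h_k$ with $|a-b|<k<a+b$. Moreover $ab\,M_1=\mc C(h_a\star h_b)$ and, with $\sigma_j=a(a-1)+b(b-1)-2j^2$,
\begin{gather}
\mc CM_j=\sigma_jM_j-(a+j)(b+j)M_{j+1}-(a-j)(b-j)M_{j-1}\ ,\label{eqn:recM}\\
Y_{ab}:=\bigl[\ms f-\ms e,[E_a,E_b^*]\bigr]^{(0)}=8\sum_{j\geq1}jM_j\ .\label{eqn:Y}
\end{gather}
\end{lemma}

\begin{proof}
The first claim is the Clebsch--Gordan rule for $[V_a,V_b]$. By \eqref{eqn:Ej},
$$ab\,M_1=\bigl[[n_+,h_a],[n_+,h_b]^*\bigr]=\sum_i i(n-i)\,\alpha_i(h_a)\alpha_i(h_b)\,\alpha_i^\vee\ .$$
Eq.\ \eqref{eqn:recM} follows from the first expression in \eqref{eqn:C2}, the Leibniz rule and \eqref{eqn:Ej}. Finally, $\ms e+\ms f=2A_0$ gives $[\ms f-\ms e,E_a]=2[A_0,E_a]$ and $[\ms f-\ms e,E_b^*]=-2[A_0,E_b^*]$. Thus $Y_{ab}=\sum_{j\in\mathbb Z}4jM_j$.
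\end{proof}

\subsection{Decay of correlations}\label{sec:mixing}
For $r\in\{2,\infty\}$ and $0<\alpha\leq1$, let
$$\Vert g\Vert_{r,\alpha}=\Vert g\Vert_r+\sup_{0\neq\xi\in\mk{sl}(2,\mathbb R)}|\xi|^{-\alpha}\,\Vert g(\,\cdot\,\exp\xi)-g\Vert_r\ ,\qquad\Vert g\Vert_*=\Vert g\Vert_{2,1/4}\ .$$
With constants independent of $X$, we have
\begin{equation}\label{eqn:norms}
\begin{gathered}
\Vert g^t\Vert_{r,\alpha}\leq Ce^{\alpha|t|}\Vert g\Vert_{r,\alpha}\ ,\qquad\Vert gh\Vert_{2,\alpha}\leq\Vert g\Vert_{2,\alpha}\Vert h\Vert_{\infty,\alpha}\ ,\\
\Vert g\Vert_*^2\leq C\Vert g\Vert_2\Vert g\Vert_{2,1/2}\ ,\qquad\Vert u\Vert_{r,\alpha}\leq C\Vert u\Vert_r\quad(u\in\mc V)\ .
\end{gathered}
\end{equation}
The last inequality comes from \eqref{eqn:ladder} for $r=2$ and from Cauchy's estimates for $r=\infty$. Bounded functions of $\Omega$ commute with the group, so their $L^2$ bounds are also bounds for $\Vert\cdot\Vert_{2,\alpha}$. By the third inequality, if $\Vert g\Vert_{2,1/2}<\infty$ then $\sum g_\lambda$ converges unconditionally to $g-\E(g)$ for $\Vert\cdot\Vert_*$.

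For $\delta>0$, let $L^2_\delta$ be the closed sum of the $\mc E_\lambda$ with $\lambda\notin(0,\delta)$. It contains $\mc V$. For a given $X$ and small $\delta$, it consists of all functions of mean zero. The next lemma adapts the usual proof of multiple mixing (cf.\ \cite{BEG}).

\begin{lemma}\label{lem:mixing}
There are $C,\sigma>0$, depending only on $n$ and $\delta$, such that for $g,h\in L^2_\delta$ and $u,v\in\mc V$,
$$|\E(g\,h^t)|\leq Ce^{-\sigma|t|}\Vert g\Vert_*\Vert h\Vert_*\ ,\qquad|\E(g\,u^sv^t)|\leq Ce^{-\sigma(|s|+|t|)}\Vert g\Vert_*\Vert u\Vert_2\Vert v\Vert_\infty\ .$$
\end{lemma}

\begin{proof}
In each irreducible summand of $L^2_\delta$, the matrix coefficients of vectors of pure weight lie in $L^{2m}$, for an integer $m$ depending only on $\delta$. By \cite{CHH}, for $g,h$ of pure weights and $y\in\ms{PSL}(2,\mathbb R)$,
$$|\E(g\cdot h(\,\cdot\,y))|\leq\Xi(y)^{1/m}\Vert g\Vert_2\Vert h\Vert_2\ ,$$
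where $\Xi(y)\leq C\Vert y\Vert^{-1/2}$ is the Harish-Chandra function. For general $g$, the part of $g$ with weights of modulus greater than $D$ has $L^2$ norm at most $CD^{-1/4}\Vert g\Vert_*$. So in general the left hand side is at most $C(D\Vert y\Vert^{-1/(2m)}+D^{-1/4})\Vert g\Vert_*\Vert h\Vert_*$. Taking $D=\Vert y\Vert^{1/(4m)}$ gives a negative power of $\Vert y\Vert$. This proves the first inequality.

Let $\mc A_R$ be the average over $[-R,R]$ along either horocycle flow. The bound just proved gives $\Vert\mc A_Rg\Vert_2\leq CR^{-\sigma}\Vert g\Vert_*$ for some $\sigma>0$, and likewise for $u$. We also have $\Vert\mc A_Rv\Vert_\infty\leq C\Vert v\Vert_\infty/R$. Indeed, in the upper half plane $q\in Q_k$ is $F(z)\,\d z^k$ with $|F|\leq\Vert q\Vert_\infty(\Im z)^{-k}$, and pushing the contour upwards gives $|\int_{-R}^RF(x+i)\,\d x|\leq2\Vert q\Vert_\infty$.

Now consider the triple product. After shifting and possibly reversing time, one factor, say $h$, is taken at a time $L\geq(|s|+|t|)/4$, and the other two at times $\leq0$. Call their product $P$. Use the horocycle flow that is expanded in positive time, and let $\epsilon=e^{-L/2}$. Then
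$$\E(P\,h^L)=\E\bigl((P-\mc A_\epsilon P)\,h^L\bigr)+\E\bigl(P\,(\mc A_{1/\epsilon}h)^L\bigr)\ .$$
Apply H\"older's inequality with exponents $2,2,\infty$ for $g,u,v$. Relative to $\Vert g\Vert_*\Vert u\Vert_2\Vert v\Vert_\infty$, the first term is $O(\epsilon^{1/4})$ and the second is $O(\epsilon^\sigma)$.
\end{proof}

For $\Vert g\Vert_*<\infty$ and $u,v\in\mc V$ we may therefore define
\begin{equation}\label{eqn:cov3}
\Cov_3(g,u,v)=\iint_{\mathbb R^2}\E\bigl((g-\E g)\,u^sv^t\bigr)\,\d s\,\d t=\int_{\mathbb R}\Cov(g,u\,v^t)\,\d t\ .
\end{equation}
This is symmetric in $u,v$, and in all three arguments when $g\in\mc V$.

\subsection{The pressure form}\label{sec:press}
Write $g\sim h$ if two H\"older functions have the same periods on all closed geodesics. The topological pressure $\mc P$ is analytic on real H\"older functions, depends only on periods, and satisfies $\mc P(g+c)=\mc P(g)+c$ for constants $c$. At a constant function one has $\mc P'=\E$ and, for $j=2,3$ and $g_i$ of mean zero,
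$$\mc P^{(j)}(g_1,\ldots,g_j)=\lim_{T\to\infty}\frac1T\,\E\Bigl(\prod_{i=1}^j\int_0^Tg_i^t\,\d t\Bigr)\ .$$
See \cite{PP,BCLS} for $j=2$ and \cite[Section 3]{Dai} for $j=3$. By Lemma \ref{lem:mixing} and dominated convergence, at a constant function $\mc P''=\Cov$ and $\mc P'''(g,u,v)=\Cov_3(g,u,v)$ for $u,v\in\mc V$.

Suppose that the lengths of a family of representations are the periods of a smooth family $f$ of positive H\"older functions. The entropy $\hbar$ is defined by $\mc P(-\hbar f)=0$. With $F=-\hbar f$, the pressure form is
\begin{equation}\label{eqn:defP}
\PP=\frac{\mc P''_F(\d F,\d F)}{-\mc P'_F(F)}\ .
\end{equation}
It equals the Hessian of the renormalized intersection \cite[Proposition 3.11]{BCLS}.

\section{Second Variation of Holonomy}\label{sec:hol}

We use the Hitchin section given by the Higgs fields
$$\Phi=\tfrac12\ms f+\phi\ ,\qquad\phi=\sum_{k=2}^nq_kE_k\ ,\qquad q=(q_2,\ldots,q_n)\in Q\ .$$
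Here the adjoint bundle is $\bigoplus_m\mk g_m\otimes K^m$, where $\mk g_m$ is the $m$-eigenspace of $\ad_{\ms h}$. Its sections are the functions $\kappa:\UX\to\mk{sl}(n,\mathbb C)$ with $\ms w\kappa=[\ms h,\kappa]$, and $1$-forms are evaluated on the unit tangent vector. Up to a scale factor on each $Q_k$, these are the coordinates of \cite{Hit,LW}. The Fuchsian locus is the subspace $Q_2$. The aim of this section is the following

\begin{proposition}{\sc[Second order Gardiner formula]}\label{pro:second}
Near $0\in Q$ there is a smooth family $f$ of $\frac12$-H\"older functions whose periods are the $\varphi$-lengths, and such that at the origin $f=1$, $\d f(u)=u$ and $\d^2f(u,v)\sim\ms H(u,v)$. Here $\ms H$ is bilinear on $\mc V$, commutes with conjugation, and for $p\in Q_a$, $q\in Q_b$,
\begin{align*}
\ms H(p,q)&=\sum_{j\geq1}(-1)^j\varphi(M_j)\int_{\mathbb R}e^{-j|t|}\,p\,q^t\,\d t\ ,\\
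\ms H(p,\bar q)&=\sum_{j\geq1}\varphi(M_j)\int_{\mathbb R}e^{-j|t|}\,p\,\bar q^{\,t}\,\d t+\varphi\left((\Omega+\mc C)^{-1}(p\bar q\,Y_{ab})\right)\ .
\end{align*}
Moreover, with $C$ depending only on $n$ and $\varphi$,
\begin{equation}\label{eqn:Hbound}
\Vert\ms H(u,v)\Vert_{2,1/2}\leq C\Vert u\Vert_2\Vert v\Vert_\infty\ .
\end{equation}
\end{proposition}

\subsection{The flat connection}
The harmonic metric depends smoothly on $q$. Write it as $H=\exp\kappa$ relative to the Fuchsian one, with $\kappa=\kappa^*$. Hitchin's equation reads
$$\tfrac12\ms h-\eta_-(H^{-1}\eta_+H)+[\Phi,H^{-1}\Phi^*H]=0\ .$$
By \eqref{eqn:casimir} and \eqref{eqn:C2}, its linearization in $\kappa$ at the origin is $-\eta_-\eta_++\frac14\ad_{\ms f}\ad_{\ms e}=\frac14(\Omega+\mc C)$. This is invertible by \eqref{eqn:gap}. Since $[\ms e,\phi]=0$, there is no term linear in $q$. So $\kappa$ vanishes to first order, as in \cite{LW}, and
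\begin{equation}\label{eqn:kappa}
\kappa=-4(\Omega+\mc C)^{-1}[\phi,\phi^*]+O(|q|^3)\ .
\end{equation}
Along the geodesic flow, the flat connection is $Z+H^{-1}\eta_+H+\Phi+H^{-1}\Phi^*H=Z+A_0+A$, where
\begin{equation}\label{eqn:A}
A=\phi+\phi^*+\eta_+\kappa+\tfrac12[\ms e,\kappa]+O(|q|^3)\ .
\end{equation}

\subsection{A general formula}
\begin{lemma}\label{lem:diag}
For a small $\frac12$-H\"older matrix valued function $A$, the operator $Z+A_0+A$ is gauge equivalent to $Z+A_0+\theta$, where $\theta$ is diagonal, $\frac12$-H\"older and analytic in $A$. The linear term of $\theta$ is $A^{(0)}$, and its quadratic term has the same periods as
\begin{equation}\label{eqn:quad}
\sum_{j\geq1}\int_0^\infty e^{-jt}\,\bigl[A^{(j)},(A^{(-j)})^t\bigr]\,\d t\ .
\end{equation}
\end{lemma}

\begin{proof}
We look for a gauge $1+\xi$ with $\xi^{(0)}=0$. The conditions are
$$\theta=(A+A\xi)^{(0)}\ ,\qquad(Z+j)\,\xi^{(j)}=-(A+A\xi-\xi\theta)^{(j)}\quad(j\neq0)\ .$$
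For $j\geq1$, the inverses $(Z\pm j)^{-1}g=\pm\int_0^\infty e^{-jt}g^{\mp t}\,\d t$ are bounded for $\Vert\cdot\Vert_{\infty,1/2}$, by \eqref{eqn:norms}. So the implicit function theorem applies. The quadratic term of $\theta$ is
$$\sum_{j\geq1}\int_0^\infty e^{-jt}\left(A^{(j)}(A^{(-j)})^t-A^{(-j)}(A^{(j)})^{-t}\right)\d t\ ,$$
and we conclude using $g\,h^{-t}\sim g^th$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:second}}
The holonomy of a closed geodesic is the inverse of parallel transport along it. So the logarithms of the moduli of its eigenvalues are the periods of $A_0+\Re\theta$, and we take $f=1+\varphi(\Re\theta)$. Its linear term is $\sum_k(q_k+\bar q_k)\varphi(h_k)=q+\bar q$.

The quadratic term has two parts. By \eqref{eqn:Ej}, substituting $\phi+\phi^*$ in \eqref{eqn:quad} gives the real function
$$\sum_{a,b}\sum_{j\geq1}M_j^{ab}\int_0^\infty e^{-jt}\bigl(q_a+(-1)^j\bar q_a\bigr)\bigl((-1)^jq_b+\bar q_b\bigr)^t\,\d t\ .$$
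The other part is the real diagonal of the quadratic term of \eqref{eqn:A}. As $\kappa=\kappa^*$, we have $\Re(\eta_+\kappa)^{(0)}=\frac12Z\kappa^{(0)}\sim0$. By \eqref{eqn:kappa} and \eqref{eqn:Y},
$$\tfrac12\Re[\ms e,\kappa]^{(0)}=\tfrac14[\ms e-\ms f,\kappa]^{(0)}=\sum_{a,b}(\Omega+\mc C)^{-1}(q_a\bar q_b\,Y_{ab})+O(|q|^3)\ .$$
Add the two parts and apply $\varphi$. Since $M_j^{ab}=M_j^{ba}$ and $g\,h^{-t}\sim g^th$, the result has the periods of $\frac12\ms H(q+\bar q,q+\bar q)$, and $\ms H(u,v)\sim\ms H(v,u)$. Polarization gives $\d^2f\sim\ms H$.

The bound \eqref{eqn:Hbound} follows from \eqref{eqn:norms}. For the resolvent term we also use \eqref{eqn:gap}, which applies because $p\bar q$ has weight $a-b$ and $Y_{ab}\in\mk a_{ab}$. \qed

\section{Correlations of Holomorphic Differentials}\label{sec:corr}

In this section we evaluate $\Cov_3$ and $\ms H$ on each eigenspace of the Casimir operator. The outcome is that they are proportional.

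\begin{theorem}{\sc[Spectral form of the second variation]}\label{thm:key}
Let $u,v\in\mc V$ have degrees $a,b$, and let $g\in\mc E_\lambda$ with $\Vert g\Vert_*<\infty$. Then
\begin{align}
\Cov_3(g,u,v)&=\Cov(g,\ms T_\lambda(u,v))\ ,\label{eqn:key1}\\
\Cov(g,\ms H(u,v))&=\rho_{ab}(\lambda)\Cov(g,\ms T_\lambda(u,v))\ .\label{eqn:key2}
\end{align}
If $\lambda$ is a pole of $\rho_{ab}$, then $\ms T_\lambda(u,v)=0$ and both left hand sides vanish.
\end{theorem}

By conjugation we may assume that $u=p\in Q_a$. Either $v=q$ or $v=\bar q$, with $q\in Q_b$. We set $\epsilon=1$ in the first case and $\epsilon=-1$ in the second.

\subsection{A differential equation}
In this paragraph $a,b\geq1$ are arbitrary. Let $\nu$ be a distribution on $\UX$ that is invariant under the geodesic flow and satisfies $\nu\circ\Omega=\lambda\nu$. Let $y(t)$ be the even part of the smooth function $t\mapsto\nu(p\,v^t)$, and write $\partial=\d/\d t$.

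\begin{lemma}\label{lem:ode}
The function $y$ satisfies
\begin{equation}\label{eqn:ode}
\bigl(\lambda+a(a-1)+b(b-1)\bigr)y=2y''-\epsilon\left[e^t(\partial+a)(\partial+b)+e^{-t}(\partial-a)(\partial-b)\right]y\ ,
\end{equation}
and decays exponentially, together with its derivatives.
\end{lemma}

\begin{proof}
By \eqref{eqn:U},
$$\Omega(gh)=(\Omega g)h+g\,\Omega h-2Zg\,Zh+U_+g\,U_-h+U_-g\,U_+h\ .$$
Holomorphicity gives $U_\pm p=(Z\mp a)p$ and $U_\pm v=\epsilon(Z\mp b)v$. Hence $U_\pm(v^t)=\epsilon e^{\mp t}(\partial\mp b)v^t$. Take $g=p$ and $h=v^t$, and apply $\nu$. By invariance, $Z$ acting on $p$ may be replaced by $-\partial$. This gives \eqref{eqn:ode} for $\nu(p\,v^t)$, and the equation is invariant under $t\mapsto-t$. In the variable $e^{-t}$, the point $t=+\infty$ is a regular singular point with exponents $a$ and $b$, which gives the decay.
\end{proof}

\begin{lemma}\label{lem:integral}
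If $\epsilon=-1$, then $y$ is determined by $y(0)$, and $\int_{\mathbb R}y=T_{ab}(\lambda)\,\nu(p\bar q)$. If $\epsilon=1$, then $y=0$ unless $\lambda=c-c^2$ with $c=a+b+m$ and $m\geq0$ even, in which case $\int_{\mathbb R}y=t^m_{ab}\,\nu(p\,Z^mq)$.
\end{lemma}

\begin{proof}
Put $\tau=\tanh(t/2)$, $d=a-b$ and $\lambda=s(1-s)$. For $\epsilon=-1$, the substitution $y=(1-\tau^2)^aF(\tau)$ turns \eqref{eqn:ode} into
\begin{equation}\label{eqn:geg}
(1-\tau^2)F''-2(d+1)\tau F'=(\lambda+d(d+1))F\ .
\end{equation}
A series $\sum c_j\tau^j$ solves it if $(j+1)(j+2)c_{j+2}=(j+d+s)(j+d+1-s)c_j$. Thus
$$y=y(0)\,(1-\tau^2)^a\,\hg\left(\tfrac{d+s}2,\tfrac{d+1-s}2;\tfrac12;\tau^2\right)\ .$$

For $\epsilon=1$, the right hand side of \eqref{eqn:ode} is
$$-4\sinh^2(t/2)\,y''-2(a+b)\sinh t\,y'-2ab\cosh t\,y\ ,$$
so $t=0$ is a regular singular point. A nonzero smooth even solution vanishes there to a finite even order $m$, and the indicial equation is $\lambda=c-c^2$ with $c=a+b+m$. So $m$ is determined by $\lambda$, and $y$ is determined by $y^{(m)}(0)=\nu(p\,Z^mq)$. The shift $t\mapsto t+i\pi$ changes the sign of $\epsilon$ and replaces $\tau$ by $1/\tau$. From the solution of \eqref{eqn:geg} in descending powers with leading exponent $-2a-m$, we thus obtain
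$$y=y^{(m)}(0)\,\frac{(2\tau)^m}{m!}\,(1-\tau^2)^a\,\hg\left(a+\tfrac m2,a+\tfrac{m+1}2;c+\tfrac12;\tau^2\right)\ .$$

Now integrate both series term by term, using (with $m=0$ in the first case)
$$\int_{\mathbb R}\tau^{m+2l}(1-\tau^2)^a\,\d t=2B\left(\tfrac{m+1}2,a\right)\frac{(\frac{m+1}2)_l}{(a+\frac{m+1}2)_l}\ .$$
The coefficients of $y(0)$ and of $y^{(m)}(0)$ are, respectively,
$$2B\left(\tfrac12,a\right)\hg\left(\tfrac{d+s}2,\tfrac{d+1-s}2;a+\tfrac12;1\right)\ ,\qquad\frac{2^{m+1}}{m!}B\left(\tfrac{m+1}2,a\right)\hg\left(a+\tfrac m2,\tfrac{m+1}2;c+\tfrac12;1\right)\ .$$
In each series the lower parameter exceeds the sum of the upper ones by $b>0$. So the convergence is absolute, and Gauss's summation formula gives $T_{ab}(\lambda)$ and $t^m_{ab}$.
\end{proof}

Taking $\nu=\E$ and $\lambda=0$, and noting that $T_{aa}(0)=\beta_a$, we obtain
\begin{equation}\label{eqn:covQ}
\Cov(p,q)=0\ ,\qquad\Cov(p,\bar q)=\beta_a\langle p,q\rangle\ .
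\end{equation}

\begin{remark}\label{rem:constant}{\em
For $q\in Q_k$, the variance of $\Re q$ is thus $\frac12\beta_k\Vert q\Vert_2^2$. This is $2/(2k-1)!$ times the value stated in Section 6 of the arXiv version of \cite{LW}. For $k=2$ it gives McMullen's constant $4/3$ \cite{McM}. We use only \eqref{eqn:covQ}.}
\end{remark}

\subsection{Proof of Theorem \ref{thm:key}}
Let $\nu=\Cov(g,\cdot)$. By Lemma \ref{lem:mixing} it is continuous for $\Vert\cdot\Vert_*$. It is flow invariant, and $\nu(h)=\nu(h_\lambda)$. If $\lambda=c-c^2$ with $c=a+b+m$, then $(p\,Z^mq)_\lambda=[p,q]_m$, because the weights of $p\,Z^mq$ lie between $a+b$ and $c$. So \eqref{eqn:key1} follows from \eqref{eqn:cov3} and Lemma \ref{lem:integral}.

Suppose that $\epsilon=1$ and $\lambda$ is not of this form with $m\geq0$ even, or that $\epsilon=-1$ and $(p\bar q)_\lambda=0$. Then $\ms T_\lambda(p,v)$, $y$ and $\nu(\ms H(p,v))$ all vanish. In the remaining cases $\lambda+\mc C$ is invertible on $\mk a_{ab}$. For $\epsilon=1$ this holds because $c\geq a+b$, and for $\epsilon=-1$ it follows from \eqref{eqn:gap}. By Lemma \ref{lem:M}, $\lambda$ is then not a pole of $\rho_{ab}$.

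Set $L_j=(-\epsilon)^j\int_{\mathbb R}e^{-j|t|}y\,\d t$ for $j\geq0$. By Proposition \ref{pro:second}, $\nu(\ms H(p,v))=\varphi(W)$, where
$$W=\sum_{j\geq1}L_jM_j+\frac{1-\epsilon}2\,y(0)\,(\lambda+\mc C)^{-1}Y_{ab}\in\mk a_{ab}\ .$$
For $j\geq1$, multiply \eqref{eqn:ode} by $2(-\epsilon)^je^{-jt}$ and integrate by parts on $(0,\infty)$. The coefficient of $y''$ is $2(1-\epsilon\cosh t)$, that of $y'$ vanishes at $0$, and $y'(0)=0$. We get
$$(\lambda+\sigma_j)L_j-(a+j-1)(b+j-1)L_{j-1}-(a-j-1)(b-j-1)L_{j+1}=-4(1-\epsilon)\,j\,y(0)\ .$$
The left hand side is the recursion adjoint to \eqref{eqn:recM}. Since $M_0=0$, and $M_j=0$ for large $j$, it follows that
$$(\lambda+\mc C)\sum_{j\geq1}L_jM_j=ab\,L_0M_1-4(1-\epsilon)\,y(0)\sum_{j\geq1}jM_j\ .$$
By \eqref{eqn:Y}, the last term cancels the contribution of $Y_{ab}$. Therefore
$$(\lambda+\mc C)W=ab\,L_0M_1=L_0\,\mc C(h_a\star h_b)\ ,$$
and $\varphi(W)=\rho_{ab}(\lambda)L_0$. As $L_0=\Cov_3(g,p,v)$, this is \eqref{eqn:key2}. \qed

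\section{The Connection and the Curvature}\label{sec:main}

We first express the connection and the curvature in terms of $\ms H$. Neither third derivatives of $f$ nor the fourth derivative of the pressure appear. Theorem \ref{thm:main} then follows from Theorem \ref{thm:key}.

\subsection{Derivatives of the pressure form}
\begin{proposition}\label{pro:jet}
At the Fuchsian point, $\PP=\Cov$ on $\mc V$, and
\begin{equation}\label{eqn:nabla}
\PP(\nabla_uv,w)=\Cov(w,\ms H(u,v))-\tfrac12\Cov_3(w,u,v)\ .
\end{equation}
Moreover $\RR(x,y,z,w)=G(x,w;y,z)-G(x,z;y,w)$, where
\begin{multline}\label{eqn:G}
G(x,w;y,z)=-\PP(x,w)\,\PP(y,z)-\PP(\nabla_xw,\nabla_yz)+\Cov(\ms H(x,w),\ms H(y,z))\\
-\tfrac12\Cov_3(\ms H(x,w),y,z)-\tfrac12\Cov_3(\ms H(y,z),x,w)\ .
\end{multline}
\end{proposition}

\begin{proof}
Use real linear coordinates on $Q$, and denote derivatives of functions by indices. Differentiating $\mc P(F)=0$ gives $\mc P'_F(F_i)=0$. At the origin $\hbar=1$ and $\E(f_i)=0$, so $\hbar_i=0$. Thus at the origin $F=-1$, $F_i=-f_i$, and $F_{ij}+f_{ij}$ is constant. Note that $\mc P''$ and $\mc P'''$ vanish when one of their arguments is constant.

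Write \eqref{eqn:defP} as $\PP_{ij}=g_{ij}/N$, where $g_{ij}=\mc P''_F(F_i,F_j)$ and $N=-\mc P'_F(F)$. Then $N_i=-\mc P''_F(F,F_i)$. So at the origin $N=1$, $N_i=0$ and $N_{ij}=-g_{ij}$. In particular $\PP=\Cov$ there, which is positive definite by \eqref{eqn:covQ}. The Christoffel symbols at the origin are
$$\tfrac12(\partial_ig_{jk}+\partial_jg_{ik}-\partial_kg_{ij})=\mc P''(F_{ij},F_k)+\tfrac12\mc P'''(F_i,F_j,F_k)\ ,$$
which is \eqref{eqn:nabla}.

Let $\mc Dg=\partial_1\partial_2g_{12}-\frac12\partial_1^2g_{22}-\frac12\partial_2^2g_{11}$. The coordinate formula for the curvature is
$$\RR(\partial_1,\partial_2,\partial_2,\partial_1)=\mc D\PP+\PP(\nabla_1\partial_2,\nabla_1\partial_2)-\PP(\nabla_1\partial_1,\nabla_2\partial_2)\ .$$
At the origin, $\mc D\PP=\mc Dg+g_{12}^2-g_{11}g_{22}$. When $\mc Dg$ is expanded, the terms containing $\mc P''''$, $F_{112}$ or $F_{122}$ cancel, leaving
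\begin{multline*}
\mc Dg=\mc P''(F_{11},F_{22})-\mc P''(F_{12},F_{12})\\
+\tfrac12\mc P'''(F_{11},F_2,F_2)+\tfrac12\mc P'''(F_{22},F_1,F_1)-\mc P'''(F_{12},F_1,F_2)\ .
\end{multline*}
This proves the formula for $\RR(u,v,v,u)$ with $u,v$ real. The form $G$ is symmetric within each pair and under the exchange of the pairs. So $G(x,w;y,z)-G(x,z;y,w)$ is an algebraic curvature tensor, and is determined by these values.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) is \eqref{eqn:covQ}. For (2), apply Theorem \ref{thm:key} to \eqref{eqn:nabla} with $g=w$. For $u,v,w$ of degrees $i,j,k$ we get
$$\PP(\nabla_uv,w)=\left(\rho_{ij}(k-k^2)-\tfrac12\right)\Cov_3(w,u,v)\ ,$$
read as $0$ at a pole. By \eqref{eqn:key1} and \eqref{eqn:covQ}, $\Cov_3(r,p,q)=0$. For the same reason, $\Cov_3(q,p,\bar r)=\Cov_3(\bar r,p,q)$ equals $\beta_c\,t^m_{ab}\langle[p,q]_m,r\rangle$ if $m=c-a-b$ is even and nonnegative, and vanishes otherwise.

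For (3), let $g=\ms H(x,w)$. By \eqref{eqn:Hbound} and Section \ref{sec:mixing}, the series $\sum g_\lambda$ converges unconditionally for $\Vert\cdot\Vert_*$. By Lemma \ref{lem:mixing}, we may substitute it in \eqref{eqn:G}, and the resulting numerical series converge absolutely. Using Theorem \ref{thm:key} twice,
\begin{align*}
\Cov_3(g_\lambda,y,z)&=\Cov(g,\ms T_\lambda(y,z))=\rho_{ab}(\lambda)\Cov(\ms T_\lambda(x,w),\ms T_\lambda(y,z))\ ,\\
\Cov(g_\lambda,\ms H(y,z))&=\rho_{cd}(\lambda)\Cov_3(g_\lambda,y,z)\ .
\end{align*}
The last term of \eqref{eqn:G} is treated in the same way. \qed

\section{Applications}\label{sec:appl}

We now prove the three consequences stated in the introduction. The first two use the connection, and the third uses the curvature tensor.

\subsection{Proof of Corollary \ref{cor:II}}
The Fuchsian locus is the linear subspace $Q_2$, so ${\rm II}$ is the normal part of $\nabla$. For $p,q\in Q_2$, Theorem \ref{thm:main} gives $\nabla_p\bar q=0$ and
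$$\nabla_pq=\sum_c\left(\rho_{22}(c-c^2)-\tfrac12\right)t_{22}^{c-4}\,[p,q]_{c-4}\ ,$$
summed over even $c$ with $4\leq c\leq n$. Now use $\rho_{22}(\lambda)=2/(\lambda+2)$, $t^0_{22}=35/9$ and $t^2_{22}=77/20$. If $n\geq4$ and $q\neq0$, then $q^2\neq0$. So ${\rm II}(u,u)=\nabla_uu$ is nonzero for every nonzero real $u$ tangent to the Fuchsian locus. \qed

\subsection{Complex lines tangent to the Fuchsian locus}
Let $q\in Q_2$ with $\Vert q\Vert_2=1$. Let $\omega$ be the spectral measure of $|q|^2$ for the Laplacian. It has mass $1$ at $0$, and mass $\Vert(|q|^2)_\lambda\Vert_2^2$ at each eigenvalue $\lambda>0$. Set
$$I=\int\frac{\d\omega}{\lambda+2}\ ,\qquad x_l=4^l\,\Vert[q,q]_l\Vert_2^2\ .$$
Note that $x_0=\Vert q\Vert_4^4\geq1$, and that $x_l=0$ for odd $l$.

\subsubsection{The Gauss equation}
For the Weil--Petersson metric $2\int_X|\mu|^2\d A$, the curvature of the complex line spanned by a harmonic Beltrami differential $\mu$ is \cite{Tro,Wol}
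$$-4\int_X|\mu|^2\,(\Omega+2)^{-1}|\mu|^2\,\d A\Big/\Bigl(\int_X|\mu|^2\,\d A\Bigr)^2\ .$$
The first variation of hyperbolic length along $\mu$ is the period of $\Re\mu$, so the vector $q+\bar q$ corresponds to $\mu=2\bar q$. Since $\beta_2=8/3$, the restriction of $\PP$ to the Fuchsian locus is $2/(3\operatorname{Area}X)$ times this metric. Its intrinsic curvature on $\mathbb Cq$ is therefore $-6I$.

The vectors $u=q+\bar q$ and $v=iq-i\bar q$ are orthogonal, of squared length $2\beta_2$. With $S={\rm II}(q,q)$, we have ${\rm II}(u,u)=-{\rm II}(v,v)=S+\bar S$ and ${\rm II}(u,v)=iS-i\bar S$. So the Gauss equation gives $K(q)=-6I+\PP(S,\bar S)/\beta_2^2$. Since $\beta_4=64/35$ and $\beta_6=1024/693$, Corollary \ref{cor:II} yields
\begin{align}
K(q)&\leq\tfrac{343}{180}\,x_0-6I&&\text{for }n\leq5\ ,\label{eqn:K5}\\
K(q)&\geq\tfrac{343}{180}\,x_0+\tfrac{11}{175}\,x_2-6I&&\text{for }n\geq6\ .\label{eqn:K6}
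\end{align}

\subsubsection{Moments of the spectral measure}
The next lemma is a form of the identities of \cite{KMP,Bon}. Let $\pi_m(\lambda)=\prod_{i=0}^{m-1}(\lambda+i(i+1))$ and $I_m=\int\pi_m\,\d\omega$.

\begin{lemma}\label{lem:moments}
For all $m\geq0$,
$$I_m=\sum_{l=0}^m\binom ml^2\,\frac{(m-l)!\,(4+l)_{m-l}^2}{(8+2l)_{m-l}}\;x_l\ .$$
\end{lemma}

\begin{proof}
Since $\eta_+\bar q=0$, eq.\ \eqref{eqn:ladder} gives $I_m=4^m\Vert\eta_+^m|q|^2\Vert_2^2=4^m\Vert q\,\eta_+^mq\Vert_2^2$. The function $q\,\eta_+^mq$ has weight $4+m$ and is killed by $\eta_-^{m+1}$. By \eqref{eqn:ladder} it is therefore an orthogonal sum $\sum_{l=0}^m\eta_+^{m-l}r_l$ with $r_l\in Q_{4+l}$. For $r\in Q_{4+l}$, integration by parts and \eqref{eqn:lower} give
\begin{align*}
\langle q\,\eta_+^mq,\eta_+^{m-l}r\rangle&=4^{l-m}\,\frac{m!}{l!}\,(4+l)_{m-l}\,\langle[q,q]_l,r\rangle\ ,\\
\Vert\eta_+^{m-l}r\Vert_2^2&=4^{l-m}\,(m-l)!\,(8+2l)_{m-l}\,\Vert r\Vert_2^2\ .
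\end{align*}
Hence $r_l=\binom ml\frac{(4+l)_{m-l}}{(8+2l)_{m-l}}[q,q]_l$, and the lemma follows.
\end{proof}

The first cases are
\begin{gather*}
I_0=x_0\ ,\quad I_1=2x_0\ ,\quad I_2=\tfrac{100}9x_0+x_2\ ,\quad I_3=120x_0+27x_2\ ,\\
I_4=\tfrac{23520}{11}x_0+\tfrac{10584}{13}x_2+x_4\ ,\quad I_5=\tfrac{627200}{11}x_0+\tfrac{403200}{13}x_2+100x_4\ .
\end{gather*}
In particular, $I_5-100I_4=-156800\,x_0-50400\,x_2$.

\subsubsection{Proof of Theorem \ref{thm:positive}}
Polynomial division gives the identity
\begin{multline*}
\frac{\lambda(\lambda-4)^2(\lambda-38)^2(\lambda+26)}{\lambda+2}\\
=\pi_5-100\,\pi_4+1496\,\pi_3+37520\,\pi_2-472320\,\pi_1+1382400-\frac{2764800}{\lambda+2}\ .
\end{multline*}
The left hand side is nonnegative for $\lambda\geq0$. Integrating against $\omega$, we find
$$2764800\,I\leq\tfrac{7896320}9\,x_0+27512\,x_2\ ,\quad\text{that is,}\quad6I\leq\tfrac{6169}{3240}\,x_0+\tfrac{3439}{57600}\,x_2\ .$$
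Now $\frac{343}{180}=\frac{6174}{3240}$ and $\frac{3439}{57600}<\frac{11}{175}$. So for $n\geq6$, eq.\ \eqref{eqn:K6} gives $K(q)\geq x_0/648\geq1/648$.

Let $n\leq5$. The restriction of $\omega$ to $(0,\infty)$ has mass $x_0-1$ and first moment $2x_0$. By the Cauchy--Schwarz inequality,
$$I\geq\frac12+\frac{(x_0-1)^2}{4x_0-2}=\frac{x_0^2}{4x_0-2}\ .$$
If $x_0\leq9/4$, this gives $6I\geq\frac{27}{14}x_0>\frac{343}{180}x_0$, and $K(q)<0$ by \eqref{eqn:K5}.

It remains to find such a $q$. Let $(p_i)$ be an orthonormal basis of $Q_2$, and let $B=\sum|p_i|^2$. By Section \ref{sec:poinc}, $B(o)$ is a constant multiple of $(\Theta_o/\d z^2)(o)$. By \eqref{eqn:tail}, the latter tends uniformly to $1$ as the injectivity radius of $X$ tends to infinity. So we may assume that $\E(B^2)<\frac98\E(B)^2$. Let $p=\sum\zeta_ip_i$, where the $\zeta_i$ are independent standard complex Gaussians. The expectation of $\Vert p\Vert_4^4$ is $2\E(B^2)$, and that of $\Vert p\Vert_2^4$ is at least $\E(B)^2$. Hence some $p$ satisfies $\Vert p\Vert_4^4<\frac94\Vert p\Vert_2^4$, and we take $q=p/\Vert p\Vert_2$. \qed

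\subsection{Pinching a separating curve}
Let $n\geq3$ and $\varphi=\sum\varphi_i\alpha_i$ with all $\varphi_i>0$. For the pressure metric, $\varphi_i=2(n-i)/(n(n-1))$. We have $\sum\varphi_i=\sum\varphi_i\alpha_i(h_3)=1$, and the $\alpha_i(h_3)$ are not all equal, since $h_3\notin\mathbb RA_0$. By strict convexity,
\begin{equation}\label{eqn:jensen}
\varrho:=\rho_{33}(0)=\sum_i\varphi_i\,\alpha_i(h_3)^2>1\ .
\end{equation}

\subsubsection{The degenerating family}
Let the length $\ell$ of a separating geodesic of $X$ tend to $0$, all other Fenchel--Nielsen coordinates being fixed. The two sides $X^\pm$ converge geometrically to once punctured surfaces $X^\pm_\infty$ of positive genus. The total length of geodesics needed to cut $X$ into three pieces stays bounded below. By the theorem of Schoen, Wolpert and Yau \cite{SWY}, the second positive eigenvalue of the Laplacian therefore stays above some $\delta>0$. Let $\lambda_1$ be the first, and $\psi$ a real eigenfunction for it with $\Vert\psi\Vert_2=1$.

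Let $\chi$ be the function of mean $0$ and norm $1$ that takes constant values $c^+>0$ on $X^+$ and $c^-<0$ on $X^-$. These values do not depend on $\ell$. Interpolating across the $1$-neighborhood of the short geodesic, whose area is $O(\ell)$, we obtain $\tilde\chi$ with $\Vert\tilde\chi-\chi\Vert_2^2+\Vert\d\tilde\chi\Vert_2^2=O(\ell)$. Expanding $\tilde\chi$ in eigenfunctions shows that $\lambda_1\to0$ and, after a choice of sign, $\Vert\psi-\chi\Vert_2\to0$.

\begin{lemma}\label{lem:w}
There are real $\PP$-unit vectors $w_1,w_2,w_3\in Q_3\oplus\overline Q_3$ such that, as $\ell\to0$,
$$\Vert w_i\Vert_\infty=O(1)\ ,\qquad\PP(w_i,w_j)\to0\quad(i\neq j)\ ,\qquad\Vert(\psi-c_i)w_i\Vert_2\to0\ ,$$
where $c_1=c_2=c^+$ and $c_3=c^-$.
\end{lemma}

\begin{proof}
Each $X^\pm_\infty$ carries a nonzero bounded holomorphic cubic differential, for instance the cube of an abelian differential on its compactification. By Section \ref{sec:poinc}, the cubic Poincar\'e series of $X^\pm_\infty$ at some point $o^\pm$ is nonzero. Let $\Theta^\pm$ be the cubic Poincar\'e series of $X$ at points converging to $o^\pm$. By \eqref{eqn:tail}, they are uniformly bounded, and converge locally uniformly in the disk to those of $X^\pm_\infty$. So their $L^2$ norms are bounded below. The width of the collar tends to infinity, so \eqref{eqn:tail} also shows that $\Theta^\pm\to0$ uniformly on $X^\mp$. Take for $w_1,w_2,w_3$ the unit multiples of $\Re\Theta^+$, $\Im\Theta^+$ and $\Re\Theta^-$.
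\end{proof}

\begin{proposition}\label{pro:asym}
As $\ell\to0$, uniformly in real $\PP$-unit vectors $x,y$,
$$\frac{\lambda_1}2\,\RR(x,y,w_j,w_i)=\varrho(\varrho-1)\,c_ic_j\bigl(\PP(x,w_i)\PP(y,w_j)-\PP(x,w_j)\PP(y,w_i)\bigr)+o(1)\ .$$
\end{proposition}

\begin{proof}
We estimate $G(x,w_i;y,w_j)$. By \eqref{eqn:Hbound}, the projections of $\ms H(x,w_i)$ and $\ms H(y,w_j)$ to $L^2_\delta$ are bounded for $\Vert\cdot\Vert_*$. Since $\mc V\subset L^2_\delta$, eq.\ \eqref{eqn:nabla} and Lemma \ref{lem:mixing} show that $\nabla_xw_i$ and $\nabla_yw_j$ have bounded length. In Theorem \ref{thm:main}(3), the sum over $\lambda\neq\lambda_1$ equals the last three terms of \eqref{eqn:G} with $\ms H$ replaced by its projection to $L^2_\delta$. By Lemma \ref{lem:mixing} it is bounded too. So up to $O(1)$, $G$ is the single term $\lambda=\lambda_1$.

The weight zero part of $\ms T_{\lambda_1}(x,w_i)$ comes from the degree $3$ part of $x$. Since $T_{33}(\lambda_1)\to\beta_3$, Lemma \ref{lem:w} shows that it equals
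$$T_{33}(\lambda_1)\,\E(xw_i\psi)\,\psi=\bigl(c_i\,\PP(x,w_i)+o(1)\bigr)\psi\ .$$
The parts of nonzero weight are bounded in $L^2$, and the numbers $\rho_{a3}(\lambda_1)$ are bounded. By Corollary \ref{cor:small}, these parts have bounded variance, whereas $\lambda_1\Cov(\psi,\psi)\to2$. By the Cauchy--Schwarz inequality they contribute $O(\lambda_1^{-1/2})$. Hence
$$\frac{\lambda_1}2\,G(x,w_i;y,w_j)=(\varrho^2-\varrho)\,c_ic_j\,\PP(x,w_i)\,\PP(y,w_j)+o(1)\ .\qedhere$$
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:pinch}}
By Proposition \ref{pro:asym} and \eqref{eqn:jensen}, the curvature of the plane spanned by $w_1,w_2$ tends to $+\infty$, and that of the plane spanned by $w_1,w_3$ tends to $-\infty$.

Suppose that $\PP$ is K\"ahler for a complex structure $J$. Then $J$ is orthogonal and skew, and
$$\RR(Jw_1,Jw_j,w_j,w_1)=\RR(w_1,w_j,w_j,w_1)\ .$$
Applying Proposition \ref{pro:asym} to both sides gives $\PP(Jw_1,w_j)^2\to1$ for both $j=2$ and $j=3$. This is impossible, since $Jw_1$ is a unit vector and $w_2,w_3$ are asymptotically orthonormal. \qed

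\appendix
\section{The Covariance on an Eigenspace}

\subsection{Explicit values}
Together with \eqref{eqn:covQ}, the next proposition determines $\Cov(g,h)$ for all $g,h\in\mc E_\lambda$ of pure weights, and hence every term of Theorem \ref{thm:main}(3). The function $\varpi$ below appears in the work of Guillarmou and Monard \cite{GM} on the X-ray transform.

\begin{proposition}\label{pro:cov}
If $g\in\mc E_\lambda$ has weight $d$, then
\begin{equation}\label{eqn:cohom}
\eta_-g\sim-\eta_+g\ ,\qquad\eta_\pm^2g\sim\tfrac14(\lambda+d(d\pm1))\,g\ .
\end{equation}
If $\lambda=s(1-s)>0$ and $\psi_1,\psi_2\in\mc E_\lambda$ have weight zero, then $\Cov(\psi_1,\eta_+\psi_2)=0$ and
\begin{gather*}
\Cov(\psi_1,\psi_2)=\varpi(\lambda)\,\E(\psi_1\psi_2)\ ,\qquad\Cov(\eta_+\psi_1,\eta_-\psi_2)=\frac{\E(\psi_1\psi_2)}{\varpi(\lambda)}\ ,\\
\text{where}\quad\varpi(\lambda)=\frac{\Gamma(\frac s2)\,\Gamma(\frac{1-s}2)}{\Gamma(\frac{1+s}2)\,\Gamma(1-\frac s2)}\ .
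\end{gather*}
\end{proposition}

\begin{proof}
Eq.\ \eqref{eqn:cohom} follows from $Zg\sim0$, $Z\eta_\pm g\sim0$ and \eqref{eqn:casimir}. Rotation of the fibers by $\pi$ reverses the flow, so it preserves $\Cov$. Hence weights of different parities are orthogonal for $\Cov$.

By the mean value property, $\E(\psi_1\psi_2^t)=P(t)\,\E(\psi_1\psi_2)$, where $P(t)=\hg(\frac s2,\frac{1-s}2;1;-\sinh^2t)$ solves $P''+\coth t\,P'+\lambda P=0$. By \eqref{eqn:U}, $U_+U_-=\Omega+Z^2-Z$. Thus
$$\E\bigl(U_+\psi_1\,(U_-\psi_2)^t\bigr)=-e^{-t}\,\E\bigl(\psi_1\,U_+U_-(\psi_2^t)\bigr)=\frac{P'(t)}{\sinh t}\,\E(\psi_1\psi_2)\ .$$
With $x=\sinh^2t$, Euler's transformation and differentiation give
$$P=\cosh t\cdot\hg\left(1-\tfrac s2,\tfrac{1+s}2;1;-x\right)\ ,\qquad\frac{P'}{\sinh t}=-\frac\lambda2\cosh t\cdot\hg\left(1+\tfrac s2,\tfrac{3-s}2;2;-x\right)\ .$$
The Mellin transform
$$\int_0^\infty\hg(A,B;C;-x)\,\frac{\d x}{\sqrt x}=\frac{\sqrt\pi\,\Gamma(A-\frac12)\Gamma(B-\frac12)\Gamma(C)}{\Gamma(A)\Gamma(B)\Gamma(C-\frac12)}\qquad\left(\Re A,\Re B>\tfrac12\right)$$
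shows that their integrals over $\mathbb R$ are $\varpi$ and $-4/\varpi$. We conclude because $U_+\psi_1\sim2\eta_+\psi_1$ and $U_-\psi_2\sim-2\eta_-\psi_2$.
\end{proof}

\begin{corollary}\label{cor:small}
As $\lambda\to0^+$ we have $\lambda\varpi(\lambda)\to2$. If $0<\lambda\leq\frac14$ and $g\in\mc E_\lambda$ has weight $d\neq0$, then $\Cov(g,\bar g)\leq C\Vert g\Vert_2^2$, with $C$ depending only on $d$.
\end{corollary}

\begin{proof}
The first claim follows from the formula for $\varpi$. For the second we may assume that $d>0$ and $g=\eta_+^d\psi$, with $\psi$ of weight zero and norm one. By \eqref{eqn:ladder}, $\Vert g\Vert_2^2$ is comparable to $\lambda$. By \eqref{eqn:cohom}, $g\sim O(\lambda)\,\psi$ if $d$ is even, and $g\sim O(1)\,\eta_+\psi$ if $d$ is odd. In both cases $\Cov(g,\bar g)=O(\lambda)$.
\end{proof}

\end{document}
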